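\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sbar}{\overline{\Symp}_c}
\newcommand{\Hbar}{\overline{\Ham}_c}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}

\title{Weinstein domains, $C^0$ symplectic topology\\ and local contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

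\begin{document}

\maketitle

\begin{abstract}
We prove that the group of compactly supported symplectic homeomorphisms of a Weinstein domain is locally contractible, in every dimension. The same holds for Hamiltonian homeomorphisms, and for symplectic and Hamiltonian diffeomorphisms endowed with the $C^0$ topology. This is a symplectic counterpart of the theorem of \v{C}ernavski\u{\i} and Edwards--Kirby. For these domains, it answers Jannaud's question on local path-connectedness, and it shows that every element of the $C^0$ symplectic mapping class group is represented by a diffeomorphism.

The proof constructs a finite product of conjugates of $\phi$ and $\phi^{-1}$ which is canonically isotopic to $\phi$ and which halves the $C^0$ norm of every small $\phi$. The conjugating maps are made of Liouville flows and of zigzags along the cores of the handles.
\end{abstract}

\setcounter{tocdepth}{1}
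\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Throughout the paper, $(W^{2n},\omega)$ is a connected Weinstein domain. We write $\Symp_c(W)$ for the group of symplectomorphisms equal to the identity near $\partial W$, and $\Ham_c(W)$ for the subgroup generated by Hamiltonians vanishing near $\partial W$. Given a Riemannian distance $d$, the \emph{$C^0$ norm} of a homeomorphism is $\|\phi\|=\sup_x d(x,\phi(x))$.

\subsubsection*{$C^0$ symplectic topology}

By the Gromov--Eliashberg theorem \cite{El87}, a uniform limit of symplectomorphisms is symplectic as soon as it is a diffeomorphism. This gives a meaning to symplectic maps without derivatives. We denote by $\Sbar(W)$ and $\Hbar(W)$ the closures of $\Symp_c(W)$ and $\Ham_c(W)$ in the homeomorphism group of $W$. Their elements are the \emph{symplectic} and the \emph{Hamiltonian homeomorphisms}. Oh and M\"uller \cite{OM07} also introduced the smaller group of \emph{hameomorphisms}, which are generated by continuous Hamiltonians.

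Much is known about individual symplectic homeomorphisms. They preserve coisotropic submanifolds \cite{HLS15}, but they can distort symplectic ones \cite{BO16}, and they can have a single fixed point on a closed manifold \cite{BHS18}. Far less is known about the groups they form, even near the identity.

\subsubsection*{Local contractibility and mapping class groups}

A topological group is \emph{locally contractible} if every neighbourhood $U$ of the identity contains a neighbourhood which contracts to a point inside $U$. For a diffeomorphism group with its smooth topology, this follows from the existence of charts. For the homeomorphism group of a compact manifold, it is a theorem of \v{C}ernavski\u{\i} \cite{Cer69} and Edwards--Kirby \cite{EK71}, on which much of the theory of topological manifolds rests. It implies for instance that close homeomorphisms are isotopic, so that the mapping class group is discrete and countable.

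Fathi \cite{Fat80} extended this theorem to measure-preserving homeomorphisms, which covers symplectic surfaces. For the standard ball, conjugation by dilations contracts $\Sbar(B^{2n})$; this is Alexander's trick, see also \cite{Sey13}. The classical proofs do not adapt to other symplectic manifolds. They use the Schoenflies theorem, or a compression of Euclidean space into a ball, and these tools ignore the symplectic form.

\subsubsection*{Local contractibility in $C^0$ symplectic topology}

Jannaud \cite{Jan21} began the study of the $C^0$ symplectic mapping class group. Using barcodes, he proved that Seidel's squared Dehn twists \cite{Sei00} keep infinite order in it for suitable Liouville domains. Further results on the map
$$J:\pi_0\big(\Symp_c(W)\big)\longrightarrow\pi_0\big(\Sbar(W)\big)$$
can be found in \cite{Jan22} and \cite[Section 8.6]{KSW26}; here the source carries the $C^\infty$ topology. These works show that certain smooth classes survive. They leave open the possibility that the target is much larger than the image of $J$, or that its path components are not open. Jannaud asked the following questions, for arbitrary symplectic manifolds \cite[Questions 2 and 3]{Jan21}.

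\begin{question}\label{q1}
Are the groups of symplectic and of Hamiltonian homeomorphisms locally path-connected?
\end{question}

\begin{question}\label{q2}
Is $J$ surjective? Is it injective?
\end{question}

He compares Question \ref{q1} to the nearby Lagrangian conjecture. Atallah, Mak and Wu \cite{AMW25} trace its version for Hamiltonian diffeomorphisms back to Banyaga \cite{Ban78}, and list closed surfaces and the standard ball as the only known cases. Their own theorem says that, for certain rational surfaces, $C^0$-small symplectomorphisms are Hamiltonian. It does not bound the size of the isotopy.

Our main theorem answers Question \ref{q1} for all Weinstein domains, with a linear estimate. These domains include disc cotangent bundles and Milnor fibres, which are the examples considered in \cite{Jan21}.

\begin{thmx}\label{thm A}
Let $W$ be a Weinstein domain of any dimension. Let $G$ be one of the groups $\Sbar(W)$, $\Hbar(W)$, $\Symp_c(W)$, $\Ham_c(W)$, with the $C^0$ topology. Then $G$ is locally contractible.

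More precisely, there are constants $\varepsilon,C>0$ and a continuous map
$$\cH:\{\phi\in G,\ \|\phi\|<\varepsilon\}\times[0,\infty]\longrightarrow G$$
such that $\cH_0(\phi)=\phi$ and $\|\cH_t(\phi)\|\le C\,2^{-t}\|\phi\|$. If $\phi\in\Symp_c(W)$, then $(\cH_t(\phi))_{0\le t<\infty}$ is a smooth symplectic isotopy.
\end{thmx}

The surjectivity in Question \ref{q2} follows, together with a description of the kernel.

\begin{corx}\label{cor B}
Let $W$ be a Weinstein domain.
\begin{enumerate}
\item The connected components of $\Sbar(W)$ are open and path-connected, and $J$ is surjective.
\item A smooth mapping class lies in $\ker J$ if and only if it has a representative of norm less than $\varepsilon$. It then has representatives of arbitrarily small norm.
\item If $\dim W\ge4$, the identity component of $\Sbar(W)$ is $\Hbar(W)$.
\end{enumerate}
\end{corx}

Jannaud distinguishes three ways in which a symplectomorphism can be non-trivial: it may avoid the connected component of the identity, its path component, or the closure of the Hamiltonian group. By Corollary \ref{cor B}, these are equivalent in dimension at least four. Density of smooth maps also controls the higher homotopy groups.

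\begin{corx}\label{cor C}
With the $C^0$ topology on all four groups, the inclusions $\Symp_c(W)\subset\Sbar(W)$ and $\Ham_c(W)\subset\Hbar(W)$ are weak homotopy equivalences. All homotopy groups of these spaces are countable.
\end{corx}

For a smooth map, the contraction is generated by a continuous Hamiltonian.

\begin{thmx}\label{thm D}
Assume that $\dim W\ge4$. Every sufficiently $C^0$-small $\phi\in\Symp_c(W)$ is the time-one map of a continuous Hamiltonian flow which stays within $C\|\phi\|$ of the identity. Consequently, an element of $\Symp_c(W)$ is a Hamiltonian homeomorphism if and only if it is a hameomorphism.
\end{thmx}

These results have two limits. We do not treat closed manifolds, nor arbitrary Liouville domains; see Appendix \ref{app}. And the path $\cH_t(\phi)$ is only continuous at $t=\infty$, so it says nothing about the injectivity of $J$ beyond Corollary \ref{cor B}.

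\subsection*{Techniques involved}

The proof uses neither Floer theory nor holomorphic curves. It turns the problem into a statement about the derivatives of finitely many smooth maps.

\subsubsection*{Words}

Alexander's trick replaces $\phi$ by a single conjugate $T\phi T^{-1}$, where $T$ is a contraction. No contraction is isotopic to the identity unless $W$ is contractible. We use instead a \emph{word}
$$w(\phi)=(T_1\phi T_1^{-1})^{e_1}\cdots(T_\ell\phi T_\ell^{-1})^{e_\ell},\qquad e_j=\pm1,\quad \textstyle\sum_j e_j=1,$$
whose \emph{letters} $T_j$ are conformally symplectic and isotopic to the identity. Deforming the letters to the identity deforms $w(\phi)$ to $\phi$. Near a given point, two neighbouring factors with opposite signs cancel if the inverses of their letters have the same germ there. Only the remaining letters need to be contracting, and they may change from one point to another. This leads to our main tool.

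\begin{thmx}\label{thm E}
For every Weinstein domain $W$ there are such a word $w$, a Riemannian distance and a number $\varepsilon>0$ with the following property. Every homeomorphism $\phi$ of $W$ which fixes $\partial W$ pointwise and has norm less than $\varepsilon$ satisfies
$$\|w(\phi)\|\le\tfrac12\|\phi\|.$$
\end{thmx}

Theorem \ref{thm A} follows by iterating $w$.

\subsubsection*{Zigzags and handles}

The negative Liouville flow contracts the directions transverse to the cores of the handles, but it stretches the cores. We compensate with a word whose surviving letters all contract the core. Its graph is a zigzag approximating the diagonal.

Gluing two conjugates of a homeomorphism by means of a product of three factors is an old idea. It is the mechanism of \v{C}ernavski\u{\i}'s proof and of Edwards' wrapping lemma; see \cite{Cer69,EK71,Sie72}. What matters here is that the construction is finite, so that its cotangent lift has bounded distortion, which the Liouville flow can absorb. We also use Liouville fields vanishing along a disc in each core, as in \cite{Sta18}, and a Lyapunov weight on the metric, as in hyperbolic dynamics.

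\subsection*{Organisation}

Section \ref{sec prelim} fixes the conventions. Section \ref{sec words} introduces words, shows how their derivatives control the $C^0$ norm, and constructs the zigzag. Section \ref{sec contracting} proves Theorem \ref{thm E}. The other statements are deduced in Section \ref{sec main}. Appendix \ref{app} contains remarks on other symplectic manifolds.

\section{Preliminaries}\label{sec prelim}

A Weinstein domain is a compact exact symplectic manifold $(W,\omega=d\lambda)$ whose Liouville field $Z$, defined by $\iota_Z\omega=\lambda$, is gradient-like for a Morse function $\rho$ having $\partial W$ as its regular maximal level set. In particular $Z$ points outwards along $\partial W$, and $d\rho(Z)>0$ away from the critical points. We extend $Z$ and $\rho$ to the completion $\widehat W$, keeping this inequality. We set $Y=-Z$ and write $\exp(tY)$ for its flow. Our sign convention for Hamiltonian fields is $\iota_{X_K}\omega=-dK$.

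The only result on Weinstein domains that we need is the following normal form.

\begin{prop}[{\cite[Proposition 12.12]{CE12}}]\label{prop normal}
One can modify $\lambda$ and $\rho$ near the critical points, without changing $\omega$, so that each critical point is the origin of a Darboux chart $(q,p,z)\in\R^k\times\R^k\times\C^{n-k}$ in which $\omega=\sum dp_a\wedge dq_a+\omega_{\C^{n-k}}$ and
\begin{equation}\label{eq Y}
Y=q\,\partial_q-2p\,\partial_p-\tfrac12 z\,\partial_z.
\end{equation}
\end{prop}

The reference gives a deformation of Weinstein structures supported near the critical points, and Moser's argument makes the symplectic form constant along it. The model is Weinstein's handle \cite{Wei91}. We assume from now on that this modification has been made. We also assume that the critical values are distinct, which is achieved by adding to $\rho$ a small function that is constant near each critical point.

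Let $\Homeo_\partial(W)$ be the group of homeomorphisms of $W$ fixing $\partial W$ pointwise. We extend its elements to $\widehat W$ by the identity. It is a topological group for the right-invariant distance $\|\phi\psi^{-1}\|$, and
$$\|\phi^{-1}\|=\|\phi\|,\qquad \|\phi\psi\|\le\|\phi\|+\|\psi\|.$$
Since $W$ is compact, changing the Riemannian metric changes the norm by a bounded factor.

\begin{dfn}
A diffeomorphism $T$ of $\widehat W$ is \emph{admissible} if there is a smooth isotopy $(T_s)_{s\in[0,1]}$ from the identity to $T$ such that $T_s(W)\subset W$ and $T_s^*\omega$ is a constant multiple of $\omega$ for each $s$.

A subgroup $G\subset\Homeo_\partial(W)$ is \emph{natural} if $TGT^{-1}\subset G$ for every admissible $T$.
\end{dfn}

We always take the isotopy to be constant near $s=0$ and $s=1$. Admissible maps are stable under composition. They include $\exp(tY)$ for $t\ge0$ and the elements of $\Ham_c(W)$. The groups $\Symp_c(W)$ and $\Ham_c(W)$ are natural, and so are their closures, because conjugation by $T$ is continuous.

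The maps $T_s$ are uniformly Lipschitz on $W$. Hence there is a constant $C_T$ such that
\begin{equation}\label{eq lip}
\|T_s\phi T_s^{-1}\|\le C_T\|\phi\|\qquad\text{for all }\phi\in\Homeo_\partial(W),\ s\in[0,1].
\end{equation}

\section{Words and zigzags}\label{sec words}

\subsection{Words and their reductions}

\begin{dfn}
A \emph{word} on a manifold $V$ is a finite list $w=\big((T_1,e_1),\dots,(T_\ell,e_\ell)\big)$, where the \emph{letters} $T_j$ are diffeomorphisms of $V$ and the signs $e_j=\pm1$ satisfy $\sum_je_j=1$. It acts on homeomorphisms by
$$w(\phi)=(T_1\phi T_1^{-1})^{e_1}\circ\cdots\circ(T_\ell\phi T_\ell^{-1})^{e_\ell}.$$
A word on $\widehat W$ is \emph{admissible} if all its letters are.
\end{dfn}

A single diffeomorphism $T$ is identified with the word $((T,+1))$.

\begin{dfn}
Let $x\in V$. A \emph{cancellation at $x$} deletes from a word two consecutive entries $(T,e),(T',-e)$ such that $T^{-1}=T'^{-1}$ near $x$. A \emph{reduction of $w$ at $x$} is a word obtained from $w$ by a finite, possibly empty, sequence of cancellations at $x$.

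Given a Riemannian metric on $V$, the \emph{cost at $x$} of a reduction is
$$\sum_T\big|dT(T^{-1}x)\big|,$$
where the sum runs over the entries of the reduction and $|\cdot|$ is the operator norm.
\end{dfn}

A reduction at $x$ is also a reduction at all nearby points, and its cost varies continuously. If all the letters of $w$ are the identity near $x$, then $w$ has a reduction at $x$ with a single letter.

Words can be composed, so that $(w'\circ w)(\phi)=w'(w(\phi))$. To obtain $w'\circ w$, replace each entry $(T',+1)$ of $w'$ by the block $(T'T_1,e_1),\dots,(T'T_\ell,e_\ell)$. Replace each entry $(T',-1)$ by the same block in reverse order and with opposite signs. The signs of the resulting list add up to $1$.

\begin{lemma}\label{lem compose}
Let $\bar w'$ be a reduction of $w'$ at $x$. For each entry $T'$ of $\bar w'$, let $\bar w_{T'}$ be a reduction of $w$ at $T'^{-1}x$. Then $w'\circ w$ has a reduction at $x$ whose letters are the $T'T$, where $T'$ runs over $\bar w'$ and $T$ over $\bar w_{T'}$.
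\end{lemma}

\begin{proof}
When two entries of $w'$ cancel at $x$, the two corresponding blocks cancel at $x$, starting from the middle. In the block of a remaining entry $T'$, the cancellations of $w$ at $T'^{-1}x$ become cancellations at $x$, since $(T'T)^{-1}=T^{-1}T'^{-1}$.
\end{proof}

\subsection{From costs to $C^0$ estimates}

The next lemma requires no regularity of $\phi$.

\begin{lemma}\label{lem cost}
Fix a Riemannian metric on $\widehat W$ and a number $\theta>0$. Let $w$ be an admissible word which has, at every point of $W$, a reduction of cost less than $\theta$. Then there is $\varepsilon>0$ such that
$$\|w(\phi)\|\le\theta\|\phi\|\qquad\text{for all }\phi\in\Homeo_\partial(W)\text{ with }\|\phi\|<\varepsilon.$$
\end{lemma}

\begin{proof}
Write $\phi_j=T_j\phi T_j^{-1}$. These maps are the identity outside $W$. By compactness, it is enough to prove the estimate on a neighbourhood of a given point $x_0\in W$.

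Choose a reduction at $x_0$ of cost less than $\theta$, and let $I$ be the set of indices of its entries. Choose numbers $L_j>|dT_j(T_j^{-1}x_0)|$, for $j\in I$, with $\sum_{j\in I}L_j<\theta$. Let $O=B(x_0,3a)$ be a ball so small that:
\begin{itemize}
\item all the equalities $T_j^{-1}=T_{j'}^{-1}$ used in the reduction hold on $O$;
\item for $j\in I$, the map $T_j$ is $L_j$-Lipschitz on $T_j^{-1}(O)$.
\end{itemize}
By \eqref{eq lip}, we have $\sum_{j=1}^\ell\|\phi_j\|<a$ when $\|\phi\|$ is small enough.

Let $y\in B(x_0,2a)$. Then $\phi_j^{\pm1}(y)\in O$, so both $T_j^{-1}y$ and $\phi^{\pm1}(T_j^{-1}y)$ lie in $T_j^{-1}(O)$. This has two consequences.
\begin{enumerate}
\item If $T_j^{-1}=T_{j'}^{-1}$ on $O$, then $T_j=T_{j'}$ on $T_j^{-1}(O)$, and hence $\phi_j^{\pm1}(y)=\phi_{j'}^{\pm1}(y)$.
\item If $j\in I$, then $d(y,\phi_j^{\pm1}(y))\le L_j\|\phi\|$.
\end{enumerate}

Now let $x\in B(x_0,a)$. Applying to $x$ any subproduct of the factors of $w(\phi)$ gives a point of $B(x_0,2a)$. By the first consequence, each cancellation leaves the image of $x$ unchanged. By the second one, the reduced product moves $x$ by at most $\sum_{j\in I}L_j\|\phi\|\le\theta\|\phi\|$.
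\end{proof}

\subsection{The zigzag word}

We set $r=3n$. The point of the next lemma is that the ball on which the cost is small, and the ball containing the supports, do not depend on $\delta$.

\begin{lemma}\label{lem zigzag}
Let $0\le k\le n$ and $\delta>0$. There is a word on $\R^k$ with the following properties.
\begin{enumerate}
\item Each letter is the time-one map of a time-dependent vector field with compact support in $\{|q|<r\}$.
\item At every point of $\{|q|\le1\}$, it has a reduction of Euclidean cost less than $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k=0$, the identity has cost zero. Assume that $k\ge1$, and fix $\sigma>1$ with $3^k/\sigma<\delta$.

We first work on the line. Choose a smooth function $g$ supported in $(-\frac12,\frac12)$, with $g'>-1$ everywhere and $g(x)=(\sigma-1)x$ near $0$. Choose an integer $m$ so large that this equality holds near $[-\frac1m,\frac1m]$. For $-m\le j\le m$, set
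$$x_j=j/m,\qquad A_j(x)=x+g(x-x_j).$$
For $-m\le j<m$, let $\beta_j$ be a smooth non-decreasing function equal to $0$ near $(-\infty,x_j]$ and to $1$ near $[x_{j+1},\infty)$, and set
$$B_j=(1-\beta_j)A_{j+1}+\beta_jA_j.$$
On $[x_j,x_{j+1}]$ we have $A_j'=A_{j+1}'=\sigma$ and $A_j-A_{j+1}=(\sigma-1)/m>0$. Hence $B_j'\ge\sigma$ on this interval. To its left $B_j=A_{j+1}$, and to its right $B_j=A_j$. So all the $A_j$ and $B_j$ are increasing diffeomorphisms supported in $(-2,2)$. Consider the word
$$(A_{-m}^{-1},+1),\ (B_{-m}^{-1},-1),\ (A_{-m+1}^{-1},+1),\ \dots,\ (B_{m-1}^{-1},-1),\ (A_m^{-1},+1).$$

Let $x\in[x_i,x_{i+1}]$. For $j<i$, we have $B_j=A_j$ near $x$, and these two entries cancel. For $j>i$, we have $B_j=A_{j+1}$ near $x$, and these two entries cancel. Only $A_i^{-1}$, $B_i^{-1}$ and $A_{i+1}^{-1}$ remain, and their inverses have derivative at least $\sigma$ at $x$. Thus, at every point of $[-1,1]$, there is a reduction with three letters, each of cost at most $1/\sigma$.

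Let $w_a$ be this word acting on the $a$-th coordinate of $\R^k$, and consider $w_1\circ\cdots\circ w_k$. Its letters are products of $k$ diffeomorphisms of the line. By Lemma \ref{lem compose}, at every point of $[-1,1]^k$ it has a reduction with $3^k$ letters. Their derivatives at the relevant points are diagonal, with entries in $(0,1/\sigma]$. The cost is therefore at most $3^k/\sigma<\delta$.

Finally, linear interpolation joins each letter to the identity through diffeomorphisms preserving the cube $[-2,2]^k$, and this cube lies in $\{|q|<r\}$. Cut off the generating vector field outside a neighbourhood of the cube. The time-one map is unchanged on the cube. Hence the reductions and the costs at points of $[-1,1]^k$ are unchanged.
\end{proof}

\section{A contracting word}\label{sec contracting}

\subsection{Results and idea of the proof}

By Lemma \ref{lem cost}, Theorem \ref{thm E} is a consequence of the following statement.

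\begin{thm}\label{thm word}
Let $W$ be a Weinstein domain. There are an admissible word $w$ and a Riemannian metric on $\widehat W$ such that $w$ has, at every point of $W$, a reduction of cost less than $\frac12$.
\end{thm}

The word will be a composition
\begin{equation}\label{eq word}
w=S\circ\mathbf u\circ N\circ S.
\end{equation}
Here $S$ is the flow of $Y$ for a time $\tau$. The map $N$ is the flow, for a much longer time $\nu$, of a modification of $Y$ which fixes a disc in each core. The word $\mathbf u$ is a cotangent lift of the zigzag words of these discs.

We will define a height function $h$ which no letter increases. Wherever a letter strictly decreases $h$, its cost can be made negligible by multiplying the metric by $e^{2Kh}$, with $K$ large. It remains to treat the points at which a letter preserves $h$. The two factors $S$ force such points to pass close to a critical point. There, $N$ contracts the directions transverse to the core and the surviving letters of $\mathbf u$ contract the core.

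The choices are made in this order: the charts, $\tau$, the word $\mathbf u$, $\nu$, and finally $K$.

\subsection{Two flows adapted to the handles}

Let $o_i$ be the critical points of $\rho$ and $c_i=\rho(o_i)$. In the charts of Proposition \ref{prop normal} we write $v=(p,z)$, so that the core is $\{v=0\}$.

\begin{lemma}\label{lem charts}
There is $\kappa>0$ such that the \emph{slabs} $\Sigma_i=\{|\rho-c_i|\le\kappa\}$ are pairwise disjoint and contained in the interior of $W$, and there are pairwise disjoint charts
$$U_i=\{|q|\le R_i,\ |v|\le2\}\subset W,\qquad R_i>r+1,$$
centred at the $o_i$, with the following properties.
\begin{enumerate}
\item[(a)] In $U_i$, the form $\omega$ is a constant multiple of the standard one, and $Y$ is given by \eqref{eq Y}.
\item[(b)] We have $|\rho-c_i|<\kappa$ on $U_i\cap\{|q|\le r+1\}$.
\item[(c)] We have $\rho<c_i-\kappa$ on $U_i\cap\{|q|=R_i\}$.
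\end{enumerate}
\end{lemma}

\begin{proof}
Start with small disjoint charts given by Proposition \ref{prop normal}, and fix a round sphere centred at $o_i$ in each core. Since $\rho$ decreases along $Y$, it is less than $c_i$ on this sphere. So it is less than $c_i-\kappa$ there if $\kappa$ is small.

Replace the coordinates by $(q/a,\ p/b,\ z/\sqrt{ab})$, with $a,b>0$. This preserves (a). Choose $a$ so small that (b) holds on the core, and let $R_i$ be the new radius of the sphere. Then choose $b$ so small that (b) and (c) hold for $|v|\le2$. For a critical point of index $0$, the variable $q$ is absent and (c) is void.
\end{proof}

We set $U_i'=U_i\cap\{|v|\le1\}$. We also fix a metric $g_0$ on $\widehat W$ which is Euclidean in each $U_i$.

\begin{lemma}\label{lem S}
For $\tau$ large enough, the map $S=\exp(\tau Y)$ has the following properties, for every $i$.
\begin{enumerate}
\item If $y\in\Sigma_i$ and $S(y)\in\Sigma_i$, then $S(y)\in U_i'$.
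\item If $y\in U_i'$ and $S(y)\in\Sigma_i$, then $|q(y)|\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compact sets $\Sigma_i\cap\exp(\tau Y)\big(\{\rho\le c_i+\kappa\}\big)$ decrease with $\tau$. A point of their intersection has its whole forward $Z$-trajectory in $\Sigma_i$, so this trajectory converges to $o_i$. The point thus lies on a $Y$-trajectory issuing from $o_i$ along the core. By (c), such a trajectory has left the slab for good when it reaches $|q|=R_i$. Hence the intersection is contained in $\{|q|<R_i,\ v=0\}$, which lies in the interior of $U_i'$. This gives the first property for $\tau$ large.

If $y\in U_i'$ and $|q(y)|>1$, the $Y$-trajectory of $y$ stays in $U_i'$ until it reaches $|q|=R_i$. This takes a time less than $\log R_i$, and from then on it lies below the slab. This gives the second property for $\tau\ge\log R_i$.
\end{proof}

We fix such a $\tau$ and set $\Lambda=\sup_W|dS|$, the norm being taken for $g_0$.

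Let $\chi(v)$ be a cut-off function equal to $1$ near $\{|v|\le1\}$ and compactly supported in $\{|v|<2\}$. Given a vector field $\xi(q)$ compactly supported in $\{|q|<r+1\}$, we denote by $\xi^\sharp$ the Hamiltonian vector field of $\chi(v)\langle p,\xi(q)\rangle$ for the standard form of the chart $U_i$. It is also Hamiltonian for $\omega$. By (b), it is supported in $\{|\rho-c_i|<\kappa\}$. Near $\{|v|\le1\}$ it is the cotangent lift of $\xi$:
\begin{equation}\label{eq lift}
\dot q=\xi(q),\qquad\dot p=-d\xi(q)^{T}p,\qquad\dot z=0.
\end{equation}

Let $\alpha$ be a smooth non-increasing function equal to $1$ on $[0,r]$ and to $0$ near $[r+1,\infty)$. Define a vector field $Y'$ on $\widehat W$ by
$$Y'=Y-\big(\alpha(|q|)\,q\big)^\sharp\quad\text{in each }U_i,\qquad Y'=Y\quad\text{elsewhere}.$$
It is complete, it satisfies $\mathcal L_{Y'}\omega=-\omega$, and it points inwards along $\partial W$. So $N=\exp(\nu Y')$ is admissible for every $\nu\ge0$.

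\begin{lemma}\label{lem N}
Let $y\in U_i'$ be a point whose $Y'$-trajectory stays in $\Sigma_i$ during the time interval $[0,\nu]$. Then $N(y)\in U_i'$ and $|v(N(y))|\le e^{-\nu/2}$. If moreover $|q(N(y))|<r$, then near $y$ we have
$$N(q,p,z)=(q,\ e^{-\nu}p,\ e^{-\nu/2}z).$$
\end{lemma}

\begin{proof}
Set $\zeta(q)=(1-\alpha(|q|))\,q$. By \eqref{eq Y} and \eqref{eq lift}, near $\{|v|\le1\}$ the field $Y'$ is
$$\dot q=\zeta(q),\qquad\dot p=-p-d\zeta(q)^Tp,\qquad\dot z=-\tfrac12z.$$
The matrix $d\zeta=(1-\alpha)\,\mathrm I-\alpha'\,qq^T/|q|$ is symmetric and non-negative. So $|v|$ decays at least like $e^{-t/2}$, and the trajectory can leave $U_i'$ only through $|q|=R_i$. This is excluded by (c), which proves the first assertion.

The function $|q|$ is non-decreasing along the trajectory. If it is less than $r$ at the end, then $\zeta$ vanishes near the whole trajectory, and the formula follows.
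\end{proof}

Finally, choose a smooth non-decreasing function $\gamma:\R\to\R$ which is constant on each interval $[c_i-\kappa,c_i+\kappa]$ and has positive derivative elsewhere. The \emph{height} is
$$h=\gamma\circ\rho.$$
Each slab is a level set of $h$. Outside the slabs, $Y'=Y$ and $dh(Y)<0$. Hence $h$ is non-increasing along both $Y$ and $Y'$, and $h(S(y))<h(y)$ unless $y$ lies in a slab.

\subsection{Zigzags along the cores}

Fix $\delta=1/(4\Lambda^2)$. For each $i$, take the word given by Lemma \ref{lem zigzag} for this $\delta$, with $k$ the index of $o_i$. Each of its letters $\bar u$ is the time-one map of a vector field $\xi_s$. Let $u$ be the time-one map of $\xi_s^\sharp$ in $U_i$, extended by the identity. Replacing each $\bar u$ by $u$ gives an admissible word $\mathbf u_i$ on $\widehat W$. We define $\mathbf u$ as the composition of the $\mathbf u_i$, in any order.

The letters of $\mathbf u$ preserve $h$ and each chart $U_i$. On $U_i$, each of them coincides with a letter $u$ of $\mathbf u_i$, and we keep the notation $\bar u$ for the underlying diffeomorphism of the core.

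There are finitely many letters. So we can find constants $c\in(0,1)$ and $C_1>0$ such that, for every letter $u$ of $\mathbf u$ and in every chart $U_i$:
\begin{enumerate}
\item[(U1)] on $\{|v|<c\}$, the map $u^{-1}$ is the cotangent lift of $\bar u^{-1}$, times the identity in $z$;
\item[(U2)] $|v(u(y))|\le C_1|v(y)|$;
\item[(U3)] $|du(q,v)|\le C_1$ and $|du(q,v)-du(q,0)|\le C_1|v|$.
\end{enumerate}
Indeed, (U1) follows from \eqref{eq lift}, and the other two properties hold because $u$ is smooth and preserves $\{v=0\}$.

\begin{lemma}\label{lem u}
Let $x'=(q,v)\in U_i$ with $|q|\le1$ and $|v|<c$. Then $\mathbf u$ has a reduction at $x'$ whose letters satisfy
$$\sum_u\big|d\bar u(\bar u^{-1}q)\big|<\delta.$$
\end{lemma}

\begin{proof}
By (U1), a cancellation of the zigzag word at $q$ gives a cancellation of $\mathbf u_i$ at $x'$. So $\mathbf u_i$ has such a reduction. For $j\neq i$, the letters of $\mathbf u_j$ are the identity near $U_i$, so $\mathbf u_j$ reduces to one letter at every point of $U_i$. We conclude with Lemma \ref{lem compose}.
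\end{proof}

\subsection{Bounding the cost of the stationary letters}

We now define $w$ by \eqref{eq word}. It is admissible. Its letters are the maps $T=SuNS$, where $u$ is a letter of $\mathbf u$. In particular its length $\ell$ does not depend on $\nu$. Every letter satisfies $h\circ T\le h$. We say that $T$ is \emph{stationary at $x$} if $h(T^{-1}x)=h(x)$.

\begin{prop}\label{prop stationary}
For every sufficiently large $\nu$ and every $x\in W$, the word $w$ has a reduction at $x$ in which the letters that are stationary at $x$ have total cost less than $\frac12$ for the metric $g_0$.
\end{prop}

\begin{proof}
We take $\nu$ so large that
\begin{equation}\label{eq nu}
C_1e^{-\nu/2}<c\qquad\text{and}\qquad 2\ell C_1e^{-\nu/2}<\delta.
\end{equation}
If no letter of $w$ is stationary at $x$, there is nothing to prove. Otherwise, let $T=SuNS$ be any stationary letter, and set
$$y=T^{-1}x,\qquad y_1=S(y),\qquad y_2=N(y_1),\qquad x'=u(y_2)=S^{-1}x.$$
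The height does not increase along this sequence, and it is the same at $y$ and at $x$. It is therefore constant. Since $h(S(y))=h(y)$, the point $y$ lies in a slab $\Sigma_i$. The points $y_1,y_2,x',x$ lie in the same slab, and so does the $Y'$-trajectory from $y_1$ to $y_2$.

We now locate these points. The first part of Lemma \ref{lem S} gives $y_1\in U_i'$. Lemma \ref{lem N} then gives $y_2\in U_i'$ and $|v(y_2)|\le e^{-\nu/2}$. By (U2) and \eqref{eq nu}, we have $x'\in U_i$ and $|v(x')|<c$. As $S(x')=x$ lies in $\Sigma_i$, the second part of Lemma \ref{lem S} gives $|q(x')|\le1$.

The point $x'$ and the index $i$ depend only on $x$, and $x'$ satisfies the hypotheses of Lemma \ref{lem u}. We take the reduction of $\mathbf u$ at $x'$ given by that lemma. By Lemma \ref{lem compose}, it induces a reduction of $w$ at $x$.

It remains to bound the cost of a stationary letter $T=SuNS$, with the notation above. By (U1), we have $q(y_2)=\bar u^{-1}(q(x'))$, so $|q(y_2)|<r$. By Lemma \ref{lem N},
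$$dN(y_1)=\mathrm{diag}\big(1,\ e^{-\nu},\ e^{-\nu/2}\big).$$
This matrix has norm at most $1$, and it is within $e^{-\nu/2}$ of the projection onto the $q$-directions. Moreover, the restriction of $du(q,0)$ to the $q$-directions is $d\bar u(q)$. Using (U3) and $|v(y_2)|\le e^{-\nu/2}$, we get
$$|du(y_2)\circ dN(y_1)|\le\big|d\bar u\big(\bar u^{-1}q(x')\big)\big|+2C_1e^{-\nu/2}.$$
The two factors $S$ are differentiated at $y$ and at $x'$, which lie in $W$. They contribute at most $\Lambda^2$. Summing over the stationary letters of the reduction, Lemma \ref{lem u} and \eqref{eq nu} bound their total cost by
$$\Lambda^2\big(\delta+2\ell C_1e^{-\nu/2}\big)<2\Lambda^2\delta=\tfrac12.\qedhere$$
\end{proof}

\subsection{Changing the metric}

\begin{proof}[Proof of Theorem \ref{thm word}]
Fix $\nu$ as in Proposition \ref{prop stationary}. For $K\ge0$, consider the metric $g_K=e^{2Kh}g_0$. The cost of a letter $T$ at $x$ for this metric is
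$$e^{-K\,(h(T^{-1}x)-h(x))}\ \big|dT(T^{-1}x)\big|_{g_0}.$$
It is independent of $K$ if $T$ is stationary at $x$. Otherwise it decreases to $0$ as $K\to\infty$.

Let $O_K$ be the set of points at which $w$ has a reduction of cost less than $\frac12$ for $g_K$. These sets are open and increase with $K$. By Proposition \ref{prop stationary}, they cover $W$. Since $W$ is compact, one of them contains $W$.
\end{proof}

\begin{rk}\label{rk nu}
The theorem holds for every sufficiently large $\nu$, with a metric depending on $\nu$. The length $\ell$ is independent of $\nu$, while all letters have conformal factor $\mu=e^{-2\tau-\nu}$. We may thus assume that $\ell\mu\le\frac14$. This will be used only for Theorem \ref{thm D}.
\end{rk}

\section{Local contractibility in $C^0$-symplectic geometry}\label{sec main}

\subsection{The contraction}

We prove Theorem \ref{thm A} in a more general form. It also applies, for example, to the group of homeomorphisms of $\widehat W$ supported in $W$ which are only locally limits of symplectic embeddings.

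\begin{thm}\label{thm natural}
Let $W$ be a Weinstein domain. There are $\varepsilon,C>0$ and a continuous map
$$\cH:\{\phi\in\Homeo_\partial(W),\ \|\phi\|<\varepsilon\}\times[0,\infty]\longrightarrow\Homeo_\partial(W)$$
such that $\cH_0(\phi)=\phi$ and $\|\cH_t(\phi)\|\le C\,2^{-t}\|\phi\|$. If $\phi$ lies in a natural subgroup, then so does $\cH_t(\phi)$ for every $t$. If $\phi\in\Symp_c(W)$, the path $(\cH_t(\phi))_{t<\infty}$ is smooth.

In particular, every natural subgroup of $\Homeo_\partial(W)$ is locally contractible.
\end{thm}

\begin{proof}
Changing the metric only changes the constants, so we use the word $w$ and the metric of Theorem \ref{thm word}. Let $\varepsilon$ be given by Lemma \ref{lem cost} for $\theta=\frac12$. If $\|\phi\|<\varepsilon$, the iterates of $w$ satisfy
$$\|w^m(\phi)\|\le2^{-m}\|\phi\|\qquad\text{for all }m\ge0.$$
Let $(T_{j,s})_{s\in[0,1]}$ be admissible isotopies from the identity to the letters of $w$, and set
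$$w_s(\phi)=(T_{1,s}\phi T_{1,s}^{-1})^{e_1}\circ\cdots\circ(T_{\ell,s}\phi T_{\ell,s}^{-1})^{e_\ell}.$$
This depends continuously on $(\phi,s)$. We have $w_1=w$, and $w_0(\phi)=\phi$ because $\sum_je_j=1$. By \eqref{eq lip}, there is $C_0$ such that $\|w_s(\phi)\|\le C_0\|\phi\|$. Define
$$\cH_{m+s}(\phi)=w_s\big(w^m(\phi)\big)\quad\text{for }m\in\mathbb N,\ s\in[0,1],\qquad\cH_\infty(\phi)=\Id.$$
The pieces agree at integer times, and $\|\cH_t(\phi)\|\le2C_0\,2^{-t}\|\phi\|$. This estimate gives continuity at $t=\infty$.

For $t<\infty$, the map $\cH_t(\phi)$ is a finite product of conjugates of $\phi^{\pm1}$ by admissible maps. So it belongs to every natural subgroup containing $\phi$. If $\phi\in\Symp_c(W)$, it depends smoothly on $t$, since the isotopies $T_{j,s}$ are constant near their ends.
\end{proof}

In the formulation of \cite[Question 2]{Jan21}, one asks for a neighbourhood $V$ of the identity, inside a given neighbourhood $U$, whose points are joined to the identity within $V$. The path component of the identity in $U$ is such a neighbourhood.

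\subsection{Connected components and homotopy groups}

\begin{proof}[Proof of Corollary \ref{cor B}]
By Theorem \ref{thm A}, the path component $G_1$ of the identity in $\Sbar(W)$ contains the open ball of radius $\varepsilon$. It is thus an open subgroup, hence also a closed one, and it is the connected component of the identity. The other components are its cosets. They are open, so each of them meets the dense subgroup $\Symp_c(W)$. This proves the first point.

Let $\mathcal K$ be the set of $\phi\in\Symp_c(W)$ which are smoothly isotopic in $\Symp_c(W)$ to maps of arbitrarily small norm. It is a subgroup of $G_1$. By Theorem \ref{thm A}, it contains every element of $\Symp_c(W)$ of norm less than $\varepsilon$. Conversely, let $\phi\in G_1\cap\Symp_c(W)$. Being connected, $G_1$ is generated by the open ball of radius $\varepsilon$. So $\phi=\psi_1\cdots\psi_m$, with all the $\psi_j$ in this ball. Replace $\psi_1,\dots,\psi_{m-1}$ by close elements of $\Symp_c(W)$, and adjust $\psi_m$ so that the product is unchanged. All the factors are then in $\Symp_c(W)$ and of norm less than $\varepsilon$, so $\phi\in\mathcal K$. Thus $G_1\cap\Symp_c(W)=\mathcal K$, which proves the second point.

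Assume that $n\ge2$. As $W$ has the homotopy type of a complex of dimension at most $n$, we have $H^1_c(\mathrm{int}\,W;\R)\cong H_{2n-1}(W;\R)=0$. So every compactly supported symplectic isotopy is Hamiltonian. If $\phi\in\mathcal K$ is isotopic to maps $\phi_m$ tending to the identity, then $\phi\phi_m^{-1}\in\Ham_c(W)$ tends to $\phi$. Hence $\mathcal K\subset\Hbar(W)$. Since $G_1$ is open, $\mathcal K$ is dense in $G_1$, and so $G_1\subset\Hbar(W)$. The reverse inclusion holds because $\Hbar(W)$ is connected.
\end{proof}

The next proof is the classical argument for uniformly locally connected dense subspaces \cite{EW42}.

\begin{proof}[Proof of Corollary \ref{cor C}]
Let $G_0$ be $\Symp_c(W)$ or $\Ham_c(W)$, and let $G$ be its closure. We use the right-invariant distance of Section \ref{sec prelim}. It suffices to show that every map $f:(D^k,\partial D^k)\to(G,G_0)$ is homotopic, relative to the boundary, to a map into $G_0$.

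Triangulate $D^k$ so finely that the image of each simplex has diameter less than $\eta$. We construct $f':D^k\to G_0$, equal to $f$ on $\partial D^k$, by induction over the skeleta. At an interior vertex, choose a value in $G_0$ within $\eta_0=\eta$ of that of $f$. Suppose that $f'$ is defined on the $(j-1)$-skeleton and is within $\eta_{j-1}$ of $f$ there. Let $\Delta$ be a $j$-simplex not contained in $\partial D^k$. Pick $\psi\in f'(\partial\Delta)$, and extend $f'$ to $\Delta$, viewed as a cone on its boundary, by
$$(a,t)\longmapsto\cH_t\big(f'(a)\psi^{-1}\big)\,\psi.$$
This takes values in $G_0$ and is within $\eta_j=(C+1)(\eta+2\eta_{j-1})$ of $f$. If $\eta$ is small enough, then $\eta_k<\varepsilon$ and all these formulas make sense. Finally, $a\mapsto\cH_t\big(f'(a)f(a)^{-1}\big)f(a)$ is a homotopy from $f'$ to $f$. It is constant on $\partial D^k$ because $\cH_t(\Id)=\Id$.

The last formula also shows that homotopy classes are open in the space of based maps $S^k\to G$. This space is separable and metrizable, so there are countably many classes.
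\end{proof}

\subsection{Hameomorphisms}

Following \cite{OM07}, a path of homeomorphisms is a \emph{continuous Hamiltonian flow} if it is the uniform limit of Hamiltonian isotopies whose Hamiltonians converge uniformly. We require these Hamiltonians to be supported in a fixed compact subset of the interior of $W$. The time-one maps of such flows are the hameomorphisms. They form a group which contains $\Ham_c(W)$ and is contained in $\Hbar(W)$.

\begin{proof}[Proof of Theorem \ref{thm D}]
Since $H^1_c(\mathrm{int}\,W;\R)=0$, each $\phi\in\Symp_c(W)$ has a unique compactly supported function $F_\phi$ with $\phi^*\lambda-\lambda=dF_\phi$. Set $A(\phi)=\sup|F_\phi|$. The identity $F_{\phi\psi}=F_\phi\circ\psi+F_\psi$ gives
$$A(\phi\psi)\le A(\phi)+A(\psi),\qquad A(\phi^{-1})=A(\phi).$$

We choose $w$ as in Remark \ref{rk nu}. For a letter $T=SuNS$, we take as isotopy $(T_s)$ the concatenation of the flows defining its factors. It is generated by vector fields $V_s=a_sY+X_{K_s}$, where $a_s\ge0$ is a number and $K_s$ has compact support in the interior of $W$. Hence $T_s^*\lambda=\mu_s\lambda+dG_s$ for some smooth functions $G_s$, with $0<\mu_s\le1$ and $\mu_1=\mu$. For $\phi_s=T_s\phi T_s^{-1}$, this gives
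\begin{equation}\label{eq action}
F_{\phi_s}\circ T_s=\mu_sF_\phi+G_s\circ\phi-G_s.
\end{equation}
Taking $s=1$ and summing over the letters, we find a constant $C_2$ such that
$$A(w(\phi))\le\ell\mu\,A(\phi)+C_2\|\phi\|\le\tfrac14A(\phi)+C_2\|\phi\|.$$
For $\|\phi\|<\varepsilon$ we have $\|w^m(\phi)\|=O(2^{-m})$. By induction, $A(w^m(\phi))=O(2^{-m})$ as well.

The isotopy $(\phi_s)$ is generated by $V_s-(\phi_s)_*V_s$. This is the Hamiltonian vector field of
$$-a_sF_{\phi_s^{-1}}+K_s-K_s\circ\phi_s^{-1}.$$
By \eqref{eq lip} and \eqref{eq action}, this function is bounded by a constant times $A(\phi)+\|\phi\|$. The supremum norm of the Hamiltonian of a product of isotopies is at most the sum of those of the factors. So the Hamiltonian generating $t\mapsto\cH_t(\phi)$ is $O(2^{-t})$, and it vanishes near integer times. Moreover, $w^m(\phi)$ is supported in $S(W)$ for $m\ge1$. Hence all these Hamiltonians vanish on a fixed collar of $\partial W$.

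Consider the path $\psi^\sigma=\cH_{1/\sigma-1}(\phi)$, for $\sigma\in[0,1]$. It goes from the identity to $\phi$ and stays within $C\|\phi\|$ of the identity. For $\sigma>0$ it is generated by a Hamiltonian of size $O(\sigma^{-2}2^{-1/\sigma})$, which tends to $0$ with $\sigma$. Replace this Hamiltonian by zero for $\sigma\le1/m$. The result is smooth, and its flow is $\psi^\sigma\circ(\psi^{1/m})^{-1}$ for $\sigma\ge1/m$. As $m\to\infty$, these flows and their Hamiltonians converge uniformly. So $(\psi^\sigma)$ is a continuous Hamiltonian flow.

Finally, an element of $\Symp_c(W)\cap\Hbar(W)$ is the product of an element of $\Ham_c(W)$ and of an element of $\Symp_c(W)$ of norm less than $\varepsilon$. It is therefore a hameomorphism.
\end{proof}

\appendix
\section{Appendix: remarks for other symplectic manifolds}\label{app}

Theorem \ref{thm A} only depends on the completion, in the following sense.

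\begin{prop}
Let $V$ be a Liouville domain whose completion is symplectomorphic to the completion of a Weinstein domain. Then the four groups of Theorem \ref{thm A} are locally contractible for $V$.
\end{prop}

\begin{proof}
The completion of $V$ contains a Weinstein domain $W'$ whose interior contains $V$. Let $Y_V$ be the negative Liouville field of $V$. For $a$ large, $W=\exp(aY_V)(W')$ lies in the interior of $V$, and it is a Weinstein domain. Conjugating by $\exp(sY_V)$, for $s\in[0,a]$, deforms each group of $V$ into the corresponding group of $W$. By \eqref{eq lip}, this multiplies norms by a bounded factor. We then apply Theorem \ref{thm A} in $W$.
\end{proof}

Let now $(M,\omega)$ be a closed symplectic manifold with $[\omega]$ integral. By Donaldson \cite{Don96} and Giroux \cite{Gir17}, it contains a symplectic hypersurface whose complement is exhausted by Weinstein domains. Theorem \ref{thm A} applies to the maps supported in any one of these domains. It does not apply to the whole group, and Theorem \ref{thm word} has no analogue on $M$.

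\begin{prop}
Let $M$ be a closed connected symplectic manifold with a Riemannian metric. There is a point $x\in M$ at which every reduction of every word with conformally symplectic letters has cost at least $1$.
\end{prop}

\begin{proof}
The total volume is finite, so the letters preserve the symplectic measure. Let $f$ be the density of the Riemannian measure with respect to it, and let $x$ be a maximum of $f$. The Riemannian Jacobian of a letter $T$ at $T^{-1}x$ is $f(x)/f(T^{-1}x)\ge1$. Hence $|dT(T^{-1}x)|\ge1$. Since the signs add up to $1$, every reduction contains at least one letter.
\end{proof}

Question \ref{q1} for closed manifolds thus requires another idea.

\end{document}
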